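# Low-rank matrix sensing at the information-theoretic limit, in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $p\times d$ matrix of rank $r$ has $k=r(p+d-r)$ degrees of freedom. We give a polynomial-time algorithm that recovers any such matrix from $(1+o(1))k$ Gaussian measurements, whatever its rank, aspect ratio and condition number. Nuclear norm minimization needs up to $3k$. Under noise, the algorithm attains the minimax risk, which we show is $(1+o(1))\sigma^2k/(n-k)$. Without knowing the rank or the noise level, it also matches the Bayes risk of a computationally unbounded statistician who knows the signal's entire spectrum. Along the way we determine the minimax risk of low-rank matrix denoising, proving a conjecture of Donoho and Gavish. All results also hold for symmetric matrices.

## 1. Problem and results

Let $\mathbb V$ be either $\mathbb R^{p\times d}$ with $p\le d$, or the space of real symmetric $d\times d$ matrices, in which case $p=d$. We write $\|\cdot\|$ for the Frobenius or Euclidean norm. We observe
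$$y_i=\langle X_i,M\rangle+\sigma z_i,\qquad i=1,\dots,n,$$
where the $X_i\in\mathbb V$ and $z_i\in\mathbb R$ are independent standard Gaussians. The unknown $M\in\mathbb V$ has rank at most $r$, with $1\le r\le p$. The manifold of rank-$r$ matrices has dimension
$$k=r(p+d-r)\quad\text{(rectangular)},\qquad k=rd-\tbinom r2\quad\text{(symmetric)}.$$
In both cases $rd/2\le k\le 2rd$. Throughout, $d$ exceeds an absolute constant, and $C$ denotes absolute constants.

Agterberg and Vidal (2025) compare the convex and nonconvex least-squares estimators in the symmetric model. Their comparison assumes $n\gg dr^2$, known rank, and a strong, well-conditioned signal. They leave open rectangular matrices, unknown rank, weak signals and $n\asymp dr$. We answer the question behind that comparison in all these regimes: what is the best possible estimator, and can it be computed efficiently?

### 1.1 Previous results

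**Sample size.** Rank minimization, which is intractable in general, succeeds with $k+1$ noiseless measurements (Eldar, Needell and Plan 2012). Nuclear norm minimization (Recht, Fazel and Parrilo 2010) has a sharp threshold, equal to $(3+o(1))k$ for square matrices with $r=o(d)$ (Donoho, Gavish and Montanari 2013; Amelunxen et al. 2014). Guarantees for nonconvex methods reach the order $k$, but not the constant $1$ (Stöger and Zhu 2024; McRae and Zhang 2026). Romanov and Gavish (2018) found experimentally that approximate message passing (AMP) with singular value shrinkage comes close to $k$.

**Risk.** Candès and Plan (2011) obtained the minimax rate $\sigma^2k/n$, up to constants, for $n\ge Ck$. Zhang et al. (2020) obtained the sharp constant for $n\gg k$ under regularity conditions.

**Bayesian models.** Schülke et al. (2016), Maillard et al. (2024) and Erba et al. (2024) predicted Bayes risks by methods of statistical physics. Xu et al. (2025) proved a variational formula for a class of rotationally invariant priors with $r\asymp p\asymp d$. State evolution describes AMP for a fixed number of iterations when $n\asymp\dim\mathbb V$ (Berthier et al. 2020). AMP is then optimal if state evolution has a unique fixed point. Maillard et al. observed this uniqueness numerically in the cases they studied.

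**Denoising.** Donoho and Gavish (2014) proved the minimax lower bound $k-r$ for estimating a rectangular $M$ in unit Gaussian noise. They asked for the true minimax risk at proportional rank. They conjectured that, for square matrices, soft thresholding loses a factor tending to $3$ as $r/d\to0$. Optimal shrinkage is known for fixed rank (Gavish and Donoho 2017) and for a given limiting spectrum (Bun et al. 2016).

### 1.2 New results

Put $\varepsilon=d^{-1/8}$ and $\Delta=C_0\varepsilon k$, where $C_0$ is a sufficiently large absolute constant. Running times count real arithmetic operations, Gaussian samples and spectral decompositions.

**Theorem 1.** There is a randomized algorithm, whose only inputs are the data and an integer $J\ge1$, that runs in time $J\cdot\mathrm{poly}(n,d)$ and has the following property. If $\sigma>0$, $\|M\|\le2^J\sigma$ and $n>k+\Delta$, then with probability at least $1-J^3e^{-d^{1/8}}$ its output satisfies
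$$\|\widehat M-M\|^2\le\sigma^2\,\frac{k+\Delta}{n-k-\Delta}.$$

For noiseless data with $\|M\|\le1$, add artificial noise of level $\sigma=2^{-J}$. Then $n\ge k+\Delta+1$ measurements give error at most $2d\cdot2^{-J}$. Conversely, if $n<k$ and $M$ has rank $r$, the rank-$r$ matrices fitting the data almost surely form a manifold of dimension $k-n$ near $M$. **Hence the threshold for polynomial-time recovery is $(1+o(1))k$.**

The next theorem describes the error for each individual $M$. Write $Y=U\operatorname{diag}(\lambda(Y))V^\top$, where $\lambda(Y)\in\mathbb R^p$ lists the singular values in decreasing order. In the symmetric case it lists the eigenvalues, and $V=U$. The range of $\lambda$ is the cone
$$\mathcal C=\{x_1\ge\dots\ge x_p\ge0\}\quad\text{(rectangular)},\qquad \mathcal C=\{x_1\ge\dots\ge x_p\}\quad\text{(symmetric)}.$$
Define *roots* $\alpha\in\mathbb R^p$, with multiplicities $m_\alpha$, as follows.

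- Symmetric case: $e_i-e_j$ for $i<j$, with multiplicity $1$.
- Rectangular case: $e_i\pm e_j$ for $i<j$, with multiplicity $1$, and $e_i$, with multiplicity $d-p$.

Write $x_\alpha=\langle\alpha,x\rangle$, which is nonnegative on $\mathcal C$. Terms with $m_\alpha=0$ are omitted from sums. With $\theta=\lambda(M)$, let $\gamma$ solve
$$\dot\gamma=b(\gamma),\qquad\gamma(0)=\theta,\qquad b(x)=\frac12\sum_\alpha m_\alpha\frac{\alpha}{x_\alpha}.\tag{1}$$
Set
$$\xi(t)=\gamma(t)-2t\dot\gamma(t),\qquad R(t)=\|\theta\|^2-\|\xi(t)\|^2,\qquad\rho(t)=R(t)/t .$$

The central fact, proved in Lemma 5, is that **$\rho$ is nonincreasing and lies in $[0,k]$, for every spectrum.** Consequently, for each real $n>0$, the equation
$$nt=\sigma^2+R(t)\tag{2}$$
has a unique solution $t(n)$. Define
$$\mathcal E(n)=R(t(n)),\qquad\mathcal P(n)=\sigma^2+\mathcal E(n).$$
Then $\mathcal E(n)\le\|M\|^2$, and
$$\mathcal E(n)\le\sigma^2k/(n-k)\qquad(n>k).\tag{3}$$

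Let $\mathcal B(n)$ be the Bayes squared-error risk when the signal is uniform on the orbit $\{M':\lambda(M')=\theta\}$, with $\theta$ and $\sigma$ known. Every orthogonally equivariant estimator has risk at least $\mathcal B(n)$ at $M$. This includes the convex and nonconvex least-squares estimators, with any tuning.

**Theorem 2.** Let $\sigma>0$.

(a) If $\|M\|\le2^J\sigma$ and $n\ge2\Delta$, then the same algorithm satisfies, with the same probability,
$$\sigma^2+\|\widehat M-M\|^2\le\frac n{n-\Delta}\,\mathcal P(n-\Delta).$$

(b) If $\|M\|\le d^{10}\sigma$ and $1\le n\le d^{10}$, then with $\delta=d^{-1/16}$,
$$\sigma^2+\mathcal B(n)\ge\exp\!\Big(-C\delta\,\frac kn\log d\Big)\,\mathcal P\big((1+\delta)n\big).$$

Theorem 1 follows from (a) and (3).

**Corollary 3.** Let $d\to\infty$, with $p$ and $r$ arbitrary, $n\le d^{10}$ and $J=\lceil10\log_2d\rceil$.

(a) *No statistical–computational gap.* Fix $c>0$. Suppose $n\ge ck$ and $\|M\|\le d^{10}\sigma$, and that either $\|M\|\le\sigma/c$ or $n\ge(1+c)k$. Then $\mathcal B(n)=\mathcal E(n)+o(\sigma^2k/n)$, and with probability tending to one,
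$$\|\widehat M-M\|^2\le\mathcal B(n)+o(\sigma^2k/n).$$

(b) *Exact minimax risk.* If $n\ge(1+d^{-1/20})k$, then
$$\inf_{\widetilde M}\ \sup_{\operatorname{rank}M\le r,\ \|M\|\le d^{10}\sigma}\mathbb E\|\widetilde M-M\|^2=(1+o(1))\frac{\sigma^2k}{n-k}.$$
This is attained by projecting $\widehat M$ onto the ball of radius $d^{10}\sigma$.

Every rotationally invariant prior is a mixture of orbit priors. So (a) gives Bayes optimality simultaneously for all invariant priors supported on the matrices it covers.

The algorithm is built on a simple denoiser. Write $Y[\zeta]=U\operatorname{diag}(\zeta)V^\top$. Let $\Pi_{\mathcal C}$ be the projection onto $\mathcal C$, which is isotonic regression. For $0<h\le\frac12$, define
$$D_h(Y,Z)=Y\Big[\Pi_{\mathcal C}\Big(\frac{\lambda(Y)-\lambda\big((1-h)Y+\sqrt{2h-h^2}\,Z\big)}h\Big)\Big].$$
Below, $G$ and $G'$ are independent standard Gaussians in $\mathbb V$. Let $\operatorname{mmse}(t)$ be the Bayes risk for the orbit prior when the signal is observed in additive noise $\sqrt t\,G$.

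**Theorem 4.** Let $h=d^{-1/4}\sqrt{\log d}$. For every $M$ of rank at most $r$ and every $\tau>0$,
$$R(\tau^2)-Chk\tau^2\le\operatorname{mmse}(\tau^2)\le\mathbb E\|D_h(M+\tau G,\tau G')-M\|^2\le R(\tau^2)+Chk\tau^2 .$$
The minimax denoising risk over matrices of rank at most $r$ is $(1+O(h))k\tau^2$.

Thus the Donoho–Gavish lower bound is asymptotically exact at every rank and aspect ratio. Together with their formula for soft thresholding, this proves their factor-$3$ conjecture.

**Scope.** The guarantees hold for each fixed $M$ and use the Gaussian design. We have not optimized the exponents, and make no claim about practical performance at small $d$.

**Credit for ideas.** The link between denoising and compressed sensing thresholds is due to Donoho, Johnstone and Montanari (2013). Our iteration is a variant of AMP, analyzed by Gaussian conditioning (Bolthausen 2014; Bayati and Montanari 2011). The denoiser is in the spirit of simulation–extrapolation (Cook and Stefanski 1994), and $\xi$ is a finite-dimensional analogue of the shrinkage formula of Bun et al. We reuse data by adding noise, as in adaptive data analysis (Dwork et al. 2015). The lower bound is an area argument, as in coding theory (Méasson et al. 2008).

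**Standard facts.** The von Neumann–Fan inequality states that $\langle A,B\rangle\le\langle\lambda(A),\lambda(B)\rangle$. Equality holds exactly when $A$ and $B$ have a simultaneous ordered decomposition. It implies
$$\langle\zeta,\lambda(Y+H)-\lambda(Y)\rangle\ge\langle Y[\zeta],H\rangle\qquad(\zeta\in\mathcal C).\tag{4}$$
We also use the inequalities
$$\|\lambda(A)-\lambda(B)\|\le\|A-B\|,\qquad\|\lambda(A)-\lambda(B)\|_\infty\le\|A-B\|_{\rm op},\qquad\mathbb E\|G\|_{\rm op}\le2\sqrt d,$$
and Gaussian concentration.

Let $I=\{i:\theta_i=0\}$. This is an interval of indices whose complement has at most $r$ elements. Let $K=\sum_\alpha m_\alpha$, and let $K_I$ be the same sum over roots supported in $I$. Direct counting gives $K-K_I=k-r$ when the rank equals $r$. In particular $K-K_I\le k$ always.

## 2. The spectral flow

Equation (1) is the gradient flow of the convex function $-\frac12\sum m_\alpha\log x_\alpha$. By the standard theory of such flows (Brezis 1973), it has a unique solution from each $\theta\in\mathcal C$, and $\gamma(t)$ is $1$-Lipschitz in $\theta$. Moreover $\gamma_\alpha(t)>0$ whenever $t>0$ and $m_\alpha>0$. Hence $\xi(t)$ is also continuous in $\theta$.

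The flow stays in $\mathcal C$. For square nonsymmetric matrices this uses that $b_p=0$ on $\{x_p=0\}$. By scaling, the flow started at $a\theta$ is $a\gamma(t/a^2)$, and
$$\frac{d}{da}\big(a\gamma(a^{-2})\big)=\xi(a^{-2}).\tag{5}$$

**Lemma 5.** For $t>0$:

1. $\xi(t)\in\mathcal C$. For each $\zeta\in\mathcal C$, the function $\langle\zeta,\xi(t)\rangle$ is nonincreasing and at most $\langle\zeta,\theta\rangle$.
2. $R$ is nondecreasing. The function $\rho=\sum_\alpha m_\alpha\xi_\alpha/\gamma_\alpha$ is nonincreasing, and $0\le\rho\le k$.
3. $\|\xi(t)-\theta\|^2\le R(t)\le kt$.

*Proof.* Put $\mathcal L_tv=\frac12\sum m_\alpha v_\alpha\gamma_\alpha(t)^{-2}\alpha$. Then $\dot\gamma=\mathcal L_t\gamma$ and $\ddot\gamma=-\mathcal L_t\dot\gamma$. Therefore
$$\dot\xi=-\dot\gamma-2t\ddot\gamma=-\mathcal L_t\xi .\tag{6}$$

*Part 1.* By continuity we may take $\theta$ in the interior of $\mathcal C$, so that (6) is regular at $0$ and $\xi(0)=\theta$. The faces of $\mathcal C$ correspond to the simple roots $e_i-e_{i+1}$, together with $e_p$ in the rectangular case. To show that (6) preserves $\mathcal C$, it suffices to check that $\langle\alpha_0,\mathcal L_tv\rangle\le0$ whenever $v\in\mathcal C$, $\alpha_0$ is simple and $v_{\alpha_0}=0$.

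Reflection in $\alpha_0^\perp$ permutes the other roots and preserves multiplicities. Pair each $\alpha\ne\alpha_0$ satisfying $\langle\alpha,\alpha_0\rangle>0$ with its reflection $\alpha'=\alpha-c\alpha_0$, where $c>0$. Then $v_{\alpha'}=v_\alpha\ge0$ and $\gamma_{\alpha'}\le\gamma_\alpha$. The pair contributes
$$\tfrac12m_\alpha v_\alpha\langle\alpha,\alpha_0\rangle\big(\gamma_\alpha^{-2}-\gamma_{\alpha'}^{-2}\big)\le0,$$
and the unpaired roots contribute zero. So $\xi(t)\in\mathcal C$. It follows that $\langle\zeta,\mathcal L_t\xi\rangle\ge0$ for $\zeta\in\mathcal C$, which gives the monotonicity.

*Part 2.* By (6), $\dot R=2\langle\xi,\mathcal L_t\xi\rangle\ge0$. Since $2\langle\gamma,\dot\gamma\rangle=K$, we have $\|\gamma\|^2=\|\theta\|^2+Kt$ and $\|\dot\gamma\|^2=-\langle\gamma,\ddot\gamma\rangle$. Expanding $\|\xi\|^2$ gives
$$\rho=K-4t\|\dot\gamma\|^2=2\langle\xi,\dot\gamma\rangle=\sum_\alpha m_\alpha\frac{\xi_\alpha}{\gamma_\alpha}\ge0,\qquad\dot\rho=4\langle\xi,\ddot\gamma\rangle .$$

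We use the classical identity
$$\|b(x)\|^2=\frac14\sum_\alpha m_\alpha^2\frac{\|\alpha\|^2}{x_\alpha^2}.$$
To verify it, multiply the sum of the cross terms by $\prod_\alpha x_\alpha$. The result is a polynomial that changes sign under every root reflection, so it vanishes on every root hyperplane. Its degree is less than the number of hyperplanes, so it is zero.

Since $b$ is a gradient, $\ddot\gamma=\frac12\nabla\|b\|^2(\gamma)$. Hence, by part 1,
$$\dot\rho=-\sum_\alpha m_\alpha^2\|\alpha\|^2\frac{\xi_\alpha}{\gamma_\alpha^3}\le0 .$$

It remains to bound $\rho(0+)$. Let $\gamma_I$ be $\gamma$ with the coordinates outside $I$ set to zero. A root whose support meets both $I$ and its complement has $\theta_\alpha>0$. So as $t\to0$,
$$2\langle\gamma_I,\dot\gamma\rangle=K_I+o(1),\qquad\text{and hence}\qquad\|\gamma_I\|^2=(K_I+o(1))t.$$
Cauchy–Schwarz gives $4t\|\dot\gamma\|^2\ge K_I-o(1)$. Therefore $\rho(0+)\le K-K_I\le k$.

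*Part 3.* We have $R=\|\theta-\xi\|^2+2\langle\xi,\theta-\xi\rangle$. The last term is nonnegative by part 1. ∎

We record one consequence of part 2. For all $t,\bar t>0$,
$$R(t)\le R(\bar t)+\rho(\bar t)(t-\bar t)_+ .\tag{7}$$

## 3. The flow approximates the noisy spectrum

The errors in the next lemma do not depend on the size of $M$. This is what makes the results uniform in the condition number.

**Lemma 6.**

1. $\|\gamma(t)-\theta\|_\infty\le C\sqrt{dt}$ and $\|\xi(t)-\theta\|_1\le Cr\sqrt{dt}$.
2. Let $\zeta$ be a random vector, possibly dependent on $G$, with $\mathbb E\|\zeta-\theta\|_1^2=O(r^2d)$. Then, for $a\in[\frac12,2]$,
$$\big|\mathbb E\langle\zeta,\lambda(aM+G)-a\gamma(a^{-2})\rangle\big|=O\big(r\sqrt{d\log d}\big).$$

*Proof.* Let $W_t$ be Brownian motion in $\mathbb V$. Put $\Lambda(t)=\lambda(M+W_t)$ and $\omega=\Lambda-\gamma$. For interior $\theta$, the Dyson equation and its singular value analogue state that
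$$d\Lambda=dB+b(\Lambda)\,dt,$$
where $B$ is a standard Brownian motion in $\mathbb R^p$. Also $\Lambda_\alpha$ never vanishes when $m_\alpha>0$ (Anderson, Guionnet and Zeitouni 2010, §4.3; Bru 1989).

For square nonsymmetric matrices, this equation holds after giving $\Lambda_p$ the sign of $\det(M+W_t)/\det M$. Removing the sign can only decrease $|\omega_p|$, and does not change the functions $\Phi$ and $H$ below.

*Step 1: uniform closeness.* We have
$$d\omega=dB-\frac12\sum_\alpha\frac{m_\alpha\omega_\alpha}{\Lambda_\alpha\gamma_\alpha}\,\alpha\,dt .$$
For $s>0$, let $\Psi(\omega)=\sum_i\cosh(s\omega_i)$. Since $\sinh$ is odd and increasing, $\omega_\alpha\langle\alpha,\nabla\Psi(\omega)\rangle\ge0$ for every root. By Itô's formula, $e^{-s^2t/2}\Psi(\omega(t))$ is a nonnegative supermartingale. Markov's inequality, optimized over $s$, gives
$$\mathbb P(\|\omega(t)\|_\infty>u)\le2d\,e^{-u^2/(2t)}.\tag{8}$$
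This extends to all $\theta$ by continuity. Since $\|\Lambda(t)-\theta\|_\infty\le\|W_t\|_{\rm op}$, the first bound in part 1 follows.

*Step 2: the bias in the direction $\theta$.* We show that
$$|\mathbb E\langle\theta,\omega(1)\rangle|\le Cr\sqrt{d\log d}.\tag{9}$$
Choose $C_1$ so that, for $t\le1$, we have $\|\gamma(t)-\theta\|_\infty\le C_1\sqrt d$, and the event $\Omega_t=\{\|W_t\|_{\rm op}\le C_1\sqrt d\}$ has probability at least $1-e^{-d}$.

Take a smooth odd function $\psi$ that vanishes for $|x|\le C_1\sqrt d$ and equals $x$ for $|x|\ge2C_1\sqrt d$, with $|\psi'|\le C$ and $|\psi''|\le C/\sqrt d$. Apply it to vectors coordinatewise. Put
$$\Phi(x)=\sum_i\int_0^{x_i}\psi,\qquad H(x)=\frac12\sum_i\psi'(x_i)+\frac12\sum_\alpha m_\alpha\frac{\langle\alpha,\psi(x)\rangle}{x_\alpha}.$$
Each quotient is an average of $\psi'$ over a segment. So each summand of $H$, counted with multiplicity, is bounded and is $C/\sqrt d$-Lipschitz for $\|\cdot\|_\infty$. Itô's formula, extended to all $\theta$ by continuity, gives
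$$\mathbb E\Phi(\Lambda(1))-\Phi(\gamma(1))=\int_0^1\Big(\mathbb EH(\Lambda)-H(\gamma)+\frac12\sum_i\psi'(\gamma_i)\Big)dt .$$
On $\Omega_t$, every summand involving only coordinates in $I$ vanishes at both $\Lambda$ and $\gamma$. At most $r+k$ summands remain. By (8), the integral is at most
$$Ck\sqrt{(\log d)/d}+Cd^2e^{-d}+Cr\le Cr\sqrt{d\log d}$$
in absolute value.

At time $1$, Taylor's formula gives
$$|\Phi(\Lambda)-\Phi(\gamma)-\langle\psi(\gamma),\omega\rangle|\le C\|\omega\|_\infty^2\,(r+d\,\mathbf 1_{\Omega_1^c}).$$
Also $\|\psi(\gamma)-\theta\|_1\le Cr\sqrt d$. Together with (8), these bounds prove (9).

For part 2, apply (8) and (9) to $aM$, and use $|\langle\zeta-\theta,\omega\rangle|\le\|\zeta-\theta\|_1\|\omega\|_\infty$ with Cauchy–Schwarz.

*Step 3: the $\ell^1$ bound.* If $r\ge d/4$, the bound follows from Lemma 5(3). Suppose $r<d/4$. The same lemma gives $\sum_{i\notin I}|\xi_i-\theta_i|\le\sqrt{rkt}$. Roots supported in $I$ have $\gamma_\alpha\le C\sqrt{dt}$, so Lemma 5(2) gives
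$$\sum_{\operatorname{supp}\alpha\subset I}m_\alpha\xi_\alpha\le Ck\sqrt{dt}.$$
In the rectangular case the left side is at least $(d-r-1)\sum_{i\in I}\xi_i$, which suffices.

In the symmetric case it is at least $\frac12|I|\sum_{i\in I}|\xi_i-\bar\xi|$, where $\bar\xi$ is the mean over $I$. Here $\sum_i\xi_i=\sum_i\theta_i$, so $|I||\bar\xi|\le\sqrt{rkt}$. This again suffices. ∎

## 4. Denoising

The algorithm needs a bound that survives small adversarial perturbations.

**Lemma 7.** Let $0<h\le\frac12$, $\ell\ge\log d$, $\beta\ge0$ and $\tau>0$. With probability at least $1-Ce^{-\ell}$ over $(G,G')$, all $Y,Z$ with $\|Y-M-\tau G\|\le\beta\tau$ and $\|Z-\tau G'\|\le\beta\tau$ satisfy
$$\|D_h(Y,Z)-M\|^2\le R(\tau^2)+C\tau^2\Big(hk+\frac{\beta^2+\ell r\log d}{h^3}\Big).$$

*Proof.* By scaling, take $\tau=1$. Write $Y=M+W$, and set
$$\mu=\frac{\lambda(Y)-\lambda(Y-hM)}h,\qquad\hat\mu=\frac{\lambda(Y)-\lambda\big((1-h)Y+\sqrt{2h-h^2}\,Z\big)}h .$$
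Let $\hat\zeta=\Pi_{\mathcal C}\hat\mu$, so that $D_h(Y,Z)=Y[\hat\zeta]$. By (4), $\langle Y[\zeta],M\rangle\ge\langle\zeta,\mu\rangle$ for $\zeta\in\mathcal C$. Hence
$$\|Y[\zeta]-M\|^2\le Q(\zeta):=\|\theta\|^2+\|\zeta\|^2-2\langle\zeta,\mu\rangle .$$

Let $\zeta_0=\xi((1-h)^{-2})$. By Lemma 5, $\zeta_0\in\mathcal C$ and $\|\zeta_0-\theta\|\le2\sqrt k$. The projection inequality $\|\hat\zeta-\hat\mu\|^2\le\|\zeta_0-\hat\mu\|^2-\|\hat\zeta-\zeta_0\|^2$ gives
$$Q(\hat\zeta)\le Q(\zeta_0)+2\langle\hat\zeta-\zeta_0,\hat\mu-\mu\rangle-\|\hat\zeta-\zeta_0\|^2 .\tag{10}$$
Put $\nu=C(\beta+\sqrt{\ell r\log d})/h$, with $C$ large.

*The last two terms of (10).* The matrix $G''=(1-h)G+\sqrt{2h-h^2}\,G'$ is standard Gaussian. The vector $h(\hat\mu-\mu)$ is within distance $3\beta$ of
$$z=\lambda((1-h)M+G)-\lambda((1-h)M+G'').$$
The two terms of $z$ have the same law, and each is a $1$-Lipschitz function of a standard Gaussian. By concentration and a union bound, with probability at least $1-Ce^{-\ell}$,
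$$\Big|\sum_{i\in S}z_i\Big|\le C\sqrt{\ell|S|}\qquad\text{for all intervals }S.$$

If $w$ is nonnegative and decreasing on an interval, summation by parts then gives
$$|\langle w,z\rangle|\le C\sqrt\ell\sum_jw_j\big(\sqrt j-\sqrt{j-1}\big)\le C\sqrt{\ell\log d}\,\|w\|.$$
Splitting into positive and negative parts extends the last bound to all monotone $w$.

For $\zeta\in\mathcal C$, the vector $\zeta-\theta$ is monotone on $I$ and has at most $r$ other coordinates. Therefore
$$|\langle\zeta-\theta,\hat\mu-\mu\rangle|\le\nu\|\zeta-\theta\|\qquad\text{for all }\zeta\in\mathcal C.$$
Applying this to $\hat\zeta$ and $\zeta_0$, the last two terms of (10) sum to at most
$$2\nu\big(\|\hat\zeta-\zeta_0\|+4\sqrt k\big)-\|\hat\zeta-\zeta_0\|^2\le\nu^2+8\nu\sqrt k .$$

*Fluctuations of $Q(\zeta_0)$.* We have $h\langle\zeta_0,\mu\rangle=F(W)$, where
$$F(W)=\langle\zeta_0,\lambda(M+W)-\lambda((1-h)M+W)\rangle .$$
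This function is Lipschitz. By (4), almost everywhere,
$$\nabla F(W)=(M+W)[\zeta_0]-((1-h)M+W)[\zeta_0].$$

Let $\|W\|_{(2r)}=\sup\{\langle W,E\rangle:\operatorname{rank}E\le2r,\ \|E\|\le1\}$. For $a\in[\frac12,1]$, put $E=(aM+W)[\theta]-M$, which has rank at most $2r$. The von Neumann–Fan inequality gives $\langle E,aM+W\rangle\ge0$. Since $\|M+E\|=\|M\|$, we also have $\langle E,M\rangle=-\|E\|^2/2$. Thus $\|E\|\le4\|W\|_{(2r)}$, and
$$\|\nabla F(W)\|\le4\sqrt k+8\|W\|_{(2r)}.$$

The variable $\|G\|_{(2r)}$ is $1$-Lipschitz in $G$ and has mean at most $C\sqrt k$. We use the Gaussian inequality $\|F-\mathbb EF\|_{L^\ell}\le C\sqrt\ell\,\|\nabla F\|_{L^\ell}$ (Pisier 1986). With Markov's inequality, it shows that with probability at least $1-Ce^{-\ell}$,
$$|F(G)-\mathbb EF(G)|\le C(\sqrt{\ell k}+\ell),\qquad\|G\|_{(2r)}\le C(\sqrt k+\sqrt\ell).$$
On this event, $|F(W)-F(G)|\le C\beta(\sqrt k+\sqrt\ell+\beta)$. Hence
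$$h^{-1}|F(W)-\mathbb EF(G)|\le C(\nu\sqrt k+\nu^2).$$

*The mean.* By Lemma 6, (5) and Lemma 5(1),
$$\frac{\mathbb EF(G)}h\ge\frac1h\int_{1-h}^1\langle\zeta_0,\xi(a^{-2})\rangle\,da-\frac{Cr\sqrt{d\log d}}h\ge\|\zeta_0\|^2-C\nu\sqrt k .$$

Combining these bounds gives $Q(\hat\zeta)\le R((1-h)^{-2})+C(\nu\sqrt k+\nu^2)$. Finish with (7) and $\nu\sqrt k\le hk+\nu^2/h$. ∎

**Proof of Theorem 4.** Take $\tau=1$. The upper bound follows by integrating the tail in Lemma 7 with $\beta=0$, since $h^{-3}r\log^2d=hrd$. The middle inequality holds because the risk of $D_h$ is constant on the orbit.

For the lower bound, let $M'$ be uniform on the orbit and $Y=M'+G$. The posterior mean $P$ is the gradient of the convex, orthogonally invariant function $Y\mapsto\log\mathbb E_{M'}e^{\langle M',Y\rangle}$. So $\langle P,Y'-Y\rangle\le0$ for every $Y'$ in the orbit of $Y$. This forces equality in the von Neumann–Fan inequality. Thus $P=Y[\zeta]$ for some $\zeta\in\mathcal C$, and
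$$\zeta=\mathbb E[\operatorname{diag}(U^\top M'V)\mid Y].$$

Now $U^\top M'V=\operatorname{diag}\lambda(Y)-U^\top GV$ differs from $\operatorname{diag}\theta$ by at most $2\|G\|_{\rm op}$ in operator norm. Its $I\times I$ block has rank at most $r$, and so has nuclear norm at most $2r\|G\|_{\rm op}$. Its diagonal is therefore within $4r\|G\|_{\rm op}$ of $\theta$ in $\ell^1$. Hence $\mathbb E\|\zeta-\theta\|_1^2\le Cr^2d$.

By (4), Lemma 6(2), (5) and Lemma 5(1),
$$\mathbb E\langle P,M'\rangle\le\frac{\mathbb E\langle\zeta,\lambda(Y+hM')-\lambda(Y)\rangle}h\le\mathbb E\langle\zeta,\xi((1+h)^{-2})\rangle+Chk .$$
Completing the square gives
$$\operatorname{mmse}(1)=\|\theta\|^2+\mathbb E\|\zeta\|^2-2\mathbb E\langle P,M'\rangle\ge R((1+h)^{-2})-Chk\ge R(1)-Chk.$$

The minimax upper bound follows from $\rho\le k$. For the minimax lower bound at noise level $\tau$, take $\theta_i=(r+1-i)_+d^5\tau$. The roots not supported in $I$ have total multiplicity $k-r$, and each satisfies $\theta_\alpha\ge d^5\tau$. For $t\le\tau^2$, Lemmas 5(3) and 6(1) show that $\xi_\alpha$ and $\gamma_\alpha$ both equal $\theta_\alpha+O(d\tau)$. The formula for $\rho$ in Lemma 5 then gives
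$$\rho(t)\ge(1-C/d)k\qquad(t\le\tau^2).\tag{11}$$
This completes the proof. ∎

## 5. The algorithm and the proof of Theorem 2(a)

Set
$$T=\lceil\varepsilon^{-1}\log^2d\rceil,\qquad n_1=\lfloor\varepsilon n/T\rfloor,\qquad n_0=n-Tn_1 .$$
Split the data into a main block of size $n_0$ and $T$ small blocks of size $n_1$. Let $A:\mathbb V\to\mathbb R^{n_0}$ be the measurement map of the main block. The *residual* of $x\in\mathbb V$ on a block is the vector $(y_i-\langle X_i,x\rangle)_i$ indexed by that block.

**One round, started at $x_1$.** For $j=1,\dots,T$:

1. Apply Gram–Schmidt to the main-block residuals of $x_1,\dots,x_j$, obtaining $u_1,\dots,u_j$.
2. Form the $n_1\times j$ matrix of residuals of $x_1,\dots,x_j$ on small block $j$. Take its QR factorization with positive diagonal. Let $a\in\mathbb R^j$ be the last column of the triangular factor divided by $\sqrt{n_0n_1}$, and let $\tau_j=\|a\|$.
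3. Draw a fresh standard Gaussian $G'_j$ and a fresh uniform unit vector $S_j$ in $\mathbb V$. Set
$$Y_j=x_j+\sum_{i\le j}a_iA^\top u_i,\qquad x_{j+1}=D_\varepsilon(Y_j,\tau_jG'_j)+\tau_jS_j .$$

The round returns $(x_T,\sqrt n\,\tau_T)$. The term $\tau_jS_j$ only serves to keep Gram–Schmidt nondegenerate.

**The full algorithm.** Start with $(x,s)=(0,\|y\|/\sqrt n)$. Repeat the following $J$ times, always on the same data:

- Let $\eta$ be the integer power of $2$ in $[2s,4s)$.
- Run a round from $x+\eta G$, with $G$ fresh, and replace $(x,s)$ by its output.

Return $\widehat M=x$. The running time is $J\cdot\mathrm{poly}(n,d)$.

For the analysis, assume the hypotheses of Theorem 2(a). Put $\ell=T\log^2d$ and
$$v(x)=\sigma^2+\|x-M\|^2,\qquad v_*=\frac n{n-\Delta}\mathcal P(n-\Delta),\qquad v_{\max}=4^Jd^5\sigma^2 .$$
Note that $\sigma^2\le v_*\le4^{J+1}\sigma^2$.

**Lemma 8.** Let $x_1$ be deterministic with $v(x_1)\le v_{\max}$. With probability at least $1-Je^{-\ell/2}$,
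$$v(x_T)\le\max\{v_*,\,d^{-5}v(x_1)\}\qquad\text{and}\qquad\tfrac14\le n\tau_T^2/v(x_T)\le4 .$$

*Proof.* Append the noise variables to $A$ as an extra column. This gives a standard Gaussian map $\tilde A:\mathbb V\oplus\mathbb R\to\mathbb R^{n_0}$. With $w_j=(M-x_j,\sigma)$, the main residual of $x_j$ is $\tilde Aw_j$, and $\|w_j\|^2=v(x_j)$.

Because of the terms $S_j$, and because $T<\dim\mathbb V$, the vectors $w_1,\dots,w_T$ are almost surely linearly independent. Let $q_1,\dots,q_T$ be their Gram–Schmidt orthonormalization. Then $u_1,\dots,u_T$ is also the orthonormalization of $\tilde Aq_1,\dots,\tilde Aq_T$.

*Step 1: Gaussian conditioning.* Let $\mathcal F_0$ contain the small blocks and all the $G'_j$ and $S_j$. Obtain $\mathcal F_j$ by also revealing $\tilde Aq_i$ and $\tilde A^\top u_i$ for $i\le j$. Then $q_j$ is $\mathcal F_{j-1}$-measurable.

We claim that, given $\mathcal F_{j-1}$, the compression of $\tilde A$ to a map from $\{q_1,\dots,q_{j-1}\}^\perp$ to $\{u_1,\dots,u_{j-1}\}^\perp$ is standard Gaussian. This holds for $j=1$. If it holds for $j$, the compression sends $q_j$ to $\chi_ju_j$, where $\chi_j^2$ is chi-squared with $n_0-j+1$ degrees of freedom. Its restriction to $q_j^\perp$ is independent of this column. So the row of that restriction in direction $u_j$, and the remaining block, are independent standard Gaussians. This proves the claim for $j+1$.

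Also $\langle u_j,\tilde Aq_i\rangle=0$ for $i<j$. Let $\Pi_j$ be the projection onto $\operatorname{span}(q_1,\dots,q_j)$. Completing each fresh row by independent Gaussians on that span, we obtain
$$\tilde A^\top u_j=\chi_jq_j+g_j-\Pi_jg_j ,$$
where $g_1,\dots,g_T$ are independent standard Gaussians in $\mathbb V\oplus\mathbb R$, independent of $\mathcal F_0$. With probability at least $1-CTe^{-\ell}$, for all $j$,
$$\|\tilde A^\top u_j-\sqrt{n_0}\,q_j-g_j\|\le C\sqrt\ell,\qquad\|g_j\|\le2d,\qquad\|G'_j\|\le2d .\tag{12}$$

*Step 2: the coefficients.* Fix $j$ and write $w_j=\sum_{i\le j}c_iq_i$. Small block $j$ is independent of $q_1,\dots,q_j$. Its augmented measurement map therefore sends $(q_1,\dots,q_j)$ to a standard Gaussian $n_1\times j$ matrix. Let $\Gamma$ be the triangular QR factor of that matrix. Uniqueness of the QR factorization gives
$$\sqrt{n_0}\,a=\Gamma c/\sqrt{n_1}.$$

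By Bartlett's decomposition, the entries of $\Gamma$ are independent. They are standard normal above the diagonal, and $\Gamma_{ii}^2$ is chi-squared with $n_1-i+1$ degrees of freedom. So with probability at least $1-CT^2e^{-\ell}$, at every step,
$$\|\sqrt{n_0}\,a-c\|\le C\sqrt{\ell/n_1}\,\|c\| .\tag{13}$$
Since $n\ge\varepsilon k\ge\varepsilon^{-7}/2$, we have $\ell/n_1\le C\varepsilon^4\log^6d$. Thus, with $t_j=v(x_j)/n$,
$$\tau_j^2=(1+O(\varepsilon))\,t_j .\tag{14}$$
This proves the second assertion of the lemma.

Let $G_i$ be the $\mathbb V$-component of $g_i$. The $\mathbb V$-component of $\sum c_iq_i$ is $M-x_j$. So (12) and (13) give
$$\Big\|Y_j-M-\sum_{i\le j}a_iG_i\Big\|\le C\big(\sqrt{\ell T}+\sqrt{\ell n_0/n_1}\big)\tau_j\le C\sqrt{\ell T/\varepsilon}\;\tau_j .\tag{15}$$

*Step 3: denoising for all coefficient vectors at once.* The vector $a$ depends on the $G_i$, so we use a net. Consider the annulus
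$$\{a\in\mathbb R^T:\ \sigma^2/4\le n\|a\|^2\le4v_{\max}\}.$$
Covering each dyadic shell separately gives a set of at most $Jd^{3T}$ points such that every $a$ in the annulus has a net point $a'$ with $\|a-a'\|\le d^{-2}\|a'\|$.

For each net point $a'$ and each $j$, apply Lemma 7 with
$$\tau=\|a'\|,\qquad G=\sum_ia'_iG_i/\|a'\|,\qquad G'=G'_j,\qquad h=\varepsilon,\qquad\beta=C\sqrt{\ell T/\varepsilon}.$$
All these events, together with (12) and (13), hold with probability at least
$$1-CT^2Jd^{3T}e^{-\ell}\ge1-Je^{-\ell/2}.$$
We work on their intersection.

Suppose $v(x_j)\le v_{\max}$. Then $a$, padded with zeros, lies in the annulus. By (12) and (15), the pair $(Y_j,\tau_jG'_j)$ satisfies the hypotheses of Lemma 7 at the corresponding net point. The error term in that lemma obeys
$$\varepsilon^{-3}(\beta^2+\ell r\log d)\le C\big(\varepsilon^{-6}\log^6d+r\varepsilon^{-4}\log^5d\big)\le\varepsilon k .$$
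Adding $\tau_jS_j$ increases the squared error by at most $C\sqrt k\,\tau_j^2\le\varepsilon k\tau_j^2$. Using (7) and (14), and choosing $C_0\ge4$ large enough, we get
$$nt_{j+1}\le\sigma^2+R(t_j)+\tfrac\Delta2\,t_j .\tag{16}$$

*Step 4: contraction.* Let $\bar t=\max\{v_*,d^{-5}v(x_1)\}/n$. Since $\bar t\ge t(n-\Delta)$ and $\rho$ is nonincreasing,
$$\sigma^2+R(\bar t)\le(n-\Delta)\bar t.$$
By (7) and (16),
$$nt_{j+1}\le\big(n-\tfrac\Delta2\big)\bar t+\big(\rho(\bar t)+\tfrac\Delta2\big)(t_j-\bar t)_+ .\tag{17}$$
We have $n\ge\rho(\bar t)+\Delta$, $\rho(\bar t)\le k$ and $\Delta\le k$. Therefore
$$\frac{\rho(\bar t)+\Delta/2}n\le\frac{k+\Delta/2}{k+\Delta}\le1-\varepsilon .$$
So $(t_{j+1}-\bar t)_+\le(1-\varepsilon)(t_j-\bar t)_+$. In particular, $v(x_j)\le v_{\max}$ persists by induction.

Since $t_1\le d^5\bar t$, the choice of $T$ gives $(t_{T-1}-\bar t)_+\le\varepsilon\bar t$. One more use of (17), with $2k\varepsilon\le\Delta/2$, gives $t_T\le\bar t$. ∎

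**Proof of Theorem 2(a).** Later rounds start at points that depend on the data. The added noise $\eta G$ controls this dependence.

Let $\mathcal D$ denote the data. Let $\phi(\mathcal D,x_1)$ be the conditional probability that a round started at $x_1$ violates the conclusion of Lemma 8. Set $\phi=0$ if $v(x_1)>v_{\max}$. For fixed $\eta$, put
$$\pi_\eta(\mathcal D)=\mathbb E_G\,\phi(\mathcal D,M+\eta G).$$
By Lemma 8 and Fubini's theorem, $\mathbb E\pi_\eta\le Je^{-\ell/2}$.

If $\|x-M\|\le\eta$, the likelihood ratio of $x+\eta G$ with respect to $M+\eta G$ has second moment $e^{\|x-M\|^2/\eta^2}\le e$. By Cauchy–Schwarz,
$$\mathbb E_G\,\phi(\mathcal D,x+\eta G)\le2\sqrt{\pi_\eta(\mathcal D)}.\tag{18}$$
This holds for every $\mathcal D$ and all such $x$ simultaneously. So $x$ may depend on the data.

Call $(x,s)$ *good* if $v(x)\le4^{J+1}\sigma^2$ and $\frac14\le s^2/v(x)\le4$. The initial state is good except with probability $2e^{-n/C}$. In a good state,
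$$\sqrt{v(x)}\le\eta\le8\sqrt{v(x)}.$$
So (18) applies, and $\eta$ is one of at most $J+5$ powers of two in $[\sigma,2^{J+4}\sigma]$.

Except with probability $e^{-\ell}$, we have $\|G\|\le2d$, and then $v(x+\eta G)\le d^3v(x)\le v_{\max}$. If the round then succeeds, its output $(x',s')$ is good and satisfies
$$v(x')\le\max\{v_*,d^{-2}v(x)\}.$$
After $J$ successful rounds, $v(\widehat M)\le v_*$.

Sum (18) over rounds and over the possible values of $\eta$, and apply Jensen's inequality. The total failure probability is at most
$$2e^{-n/C}+J\big(e^{-\ell}+2(J+5)\sqrt J\,e^{-\ell/4}\big)\le J^3e^{-d^{1/8}}.\qquad∎$$

## 6. Optimality

**Proof of Theorem 2(b).** Let $L=2d^{10}$. For $0<x\le L$, put
$$f(x)=\log\big(1+\mathcal B(\lfloor x\rfloor)/\sigma^2\big),\qquad g(x)=\log\big(\mathcal P(x)/\sigma^2\big).$$
Both functions are nonincreasing, with values in $[0,C\log d]$. We show that $f$ lies essentially below $g$, yet encloses essentially as much area.

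*Step 1: $f$ is essentially below $g$.* Run the algorithm with $J=\lceil10\log_2d\rceil$, and project its output onto the ball of radius $\|\theta\|$. For integers $m\ge2\Delta$, part (a) gives
$$\sigma^2+\mathcal B(m)\le\frac m{m-\Delta}\mathcal P(m-\Delta)+\frac{\sigma^2}L .\tag{19}$$
Hence $f(x)\le g(x-2\Delta)+C\Delta/x+1/L$ for $x\ge3\Delta$. The integral of $g(x-2\Delta)-g(x)$ telescopes to at most $C\Delta\log d$. Therefore
$$\int_0^L(f-g)_+\le C\varepsilon k\log d .\tag{20}$$

*Step 2: the area under $f$.* Let $\mathcal I$ be the mutual information between the orbit-distributed signal and $L$ measurements. Given $m$ measurements, the posterior mean predicts $y_{m+1}$ with mean squared error $\sigma^2+\mathcal B(m)$. The chain rule and the Gaussian maximum-entropy bound give
$$2\mathcal I\le\int_0^Lf .$$

With probability at least $1-e^{-d^2/2}$, the design with $L$ rows has smallest singular value at least $\sqrt L-2d$. On that event, the data can be used to simulate a direct observation of the signal in white noise of variance $\sigma^2/(\sqrt L-2d)^2$.

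The mutual information of a direct observation with noise variance $1/S$ is $\frac12\int_0^S\operatorname{mmse}(1/s)\,ds$ (Guo, Shamai and Verdú 2005). It is concave in $S$. By data processing,
$$2\mathcal I\ge(1-\varepsilon)\int_0^{L/\sigma^2}\operatorname{mmse}(1/s)\,ds .$$

By Theorem 4, $R(1/s)-(1-\varepsilon)\operatorname{mmse}(1/s)\le C\varepsilon k/s$. Use this for $s\ge d^{-20}\sigma^{-2}$, and use $R\le d^{20}\sigma^2$ for smaller $s$. This yields
$$\int_0^Lf\ge\int_0^{L/\sigma^2}R(1/s)\,ds-C\varepsilon k\log d .\tag{21}$$

*Step 3: the area under $g$.* Let $s(x)=1/t(x)=x/\mathcal P(x)$. Then $\mathcal E=R(1/s)$ and $x\,dg=s\,d\mathcal E$. Integrating by parts twice,
$$\int_0^Lg=Lg(L)-s(L)\mathcal E(L)+\int_0^{s(L)}R(1/s)\,ds .$$
Here $s(L)\le L/\sigma^2$. By (3),
$$Lg(L)-s(L)\mathcal E(L)\le L\,\mathcal E(L)^2/\sigma^4\le1.$$

Combining this with (20) and (21) gives $\int_0^L(g-f)_+\le C\varepsilon k\log d$. By monotonicity,
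$$\delta n\,\big(g((1+\delta)n)-f(n)\big)\le\int_n^{(1+\delta)n}(g-f)\le C\varepsilon k\log d .$$
Since $\varepsilon=\delta^2$, this is the claim. ∎

**Proof of Corollary 3.** (a) Equation (2) reads $x=\sigma^2s+\rho(1/s)$. Since $\rho$ is nonincreasing, $s'(x)\le\sigma^{-2}$. As $g=\log\big(x/(\sigma^2s)\big)$, it follows that
$$0\le-xg'(x)\le\mathcal E(x)/\sigma^2 .$$
For $x=(1+o(1))n$, the right side is $O(k/n)$. This follows from (3) when $n\ge(1+c)k$, and from $\mathcal E\le\|M\|^2$ otherwise. Hence $\mathcal P(x)=\mathcal P(n)+o(\sigma^2k/n)$ and $\mathcal P(n)=O(\sigma^2)$. Now apply Theorem 2 and (19).

(b) The upper bound follows from Theorem 1. Indeed $\Delta=o(n-k)$, and after projection the failure event contributes $o(\sigma^2k/n)$.

For the lower bound, use the orbit prior with the spectrum in (11), taking $\tau=\sigma$. Let $m=(1+\delta)n$ and $k'=(1-C/d)k$. Since $m\ge k+1$, we have $t(m)\le\sigma^2$. So (11) gives $\mathcal P(m)\ge\sigma^2m/(m-k')$. Theorem 2(b) then yields
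$$\mathcal B(n)\ge\sigma^2\,\frac{k'-C\delta k\log d}{m-k'}=(1-o(1))\frac{\sigma^2k}{n-k},$$
because $\delta n=o(n-k)$. The minimax risk is at least this Bayes risk. ∎
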